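# On Convergent Poincaré–Moser Reduction for Minimal Holomorphically Nondegenerate CR Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Firstly, we prove that every real-analytic generic submanifold $M\subset\mathbb C^N$ which is minimal and holomorphically nondegenerate has a *convergent* normal form, defined by linear conditions on its complex graphing function. Dimension and codimension are arbitrary, and no rank is assumed constant. Neither hypothesis can be dropped.

Secondly, for perturbations of a nondegenerate weighted homogeneous model, the normal space depends only on the model. This covers everywhere 2-nondegenerate hypersurfaces of constant Levi rank in all dimensions, all finite type hypersurfaces of $\mathbb C^2$, and all Levi nondegenerate submanifolds of higher codimension.

Thirdly, for finitely nondegenerate hypersurfaces, we write the conditions explicitly.

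## 1. Introduction

The 2-nondegenerate hypersurfaces $M^5\subset\mathbb C^3$ of constant Levi rank 1 form a class $\mathfrak C_{2,1}$, whose model is:
$$
\operatorname{Im}w=\frac{z\bar z+\frac12\bar z^2\zeta+\frac12z^2\bar\zeta}{1-\zeta\bar\zeta}.\tag{1.1}
$$
Foo–Merker–Ta [FMT] and Kolář–Kossovskiy [KK] proved that each real-analytic member of this class has a convergent normal form, unique up to the isotropy group of (1.1). This is the analog of the Chern–Moser theorem [CM] on Levi nondegenerate hypersurfaces.

Convergent normal forms are also known at generic Levi degeneracies [KZ1], for finite type hypersurfaces of $\mathbb C^2$ containing a transverse curve of constant type [KZ2], and for some low-dimensional classes of higher codimension (see [KKZ, Sa]). Beyond these cases, the picture is incomplete. Ebenfelt's normal forms [Eb] are formal. Kolář's normal form in $\mathbb C^2$ [Ko1] can diverge [Ko2]. For Levi nondegenerate submanifolds of higher codimension, Lamel–Stolovitch [LS] obtain convergence under an extra condition on the formal normal form. The general theorem of Olver–Sabzevari–Valiquette [OSV] requires nonsingularity assumptions and a well-posed cross-section. In the higher-dimensional analogs of $\mathfrak C_{2,1}$, Gregorovič–Kolář–Sykes [GKS] determine and normalize the models.

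We treat all these classes together. Let $M\ni0$ be a generic submanifold of $\mathbb C^N=\mathbb C^n\times\mathbb C^d$, written in coordinates $Z=(z,w)$ as a complex graph:
$$
\bar w=\Theta(z,w,\bar z).
$$
It is *minimal* when it is of finite type in the sense of Kohn and Bloom–Graham. It is *holomorphically nondegenerate* when no nonzero holomorphic vector field germ is tangent to it. A minimal $M$ has Bloom–Graham coordinates, with weights $[z]=[\bar z]=1$ and $[w_j]\geqslant2$ (Section 2). We write $O(k)$ for terms of weight $\geqslant k$, and $\Theta^{\leqslant L}$ for the sum of the terms of $\Theta$ of weight $\leqslant L$.

**Theorem 1.1. [Main]** *Let $M$ be real-analytic, minimal and holomorphically nondegenerate at $0$, in Bloom–Graham coordinates. There is an integer $\kappa$ such that, for every large enough $L$, one can construct from $\Theta^{\leqslant L}$ a real vector space $\mathcal N$ of series $O(L+1)$ with the properties below. It is defined by linear equations, each involving finitely many Taylor coefficients.*

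*Let $M'$ be any formal generic submanifold $\bar w=\Theta^{\leqslant L}+O(L+1)$. Call a formal change of coordinates normalizing if it gives $M'$ an equation:*
$$
\bar w=\Theta^{\leqslant L}+R,\qquad R\in\mathcal N.
$$

1. *For each $\psi\in\operatorname{Aut}(M,0)$, exactly one normalizing map has the form $\psi+O(\kappa)$. This is a bijection from $\operatorname{Aut}(M,0)$ onto the set of normalizing maps of $M'$.*
2. *If $M'$ is real-analytic, every normalizing map converges.*
3. *$M$ has a single normal form, and $M'$ is formally equivalent to $M$ if and only if it has that normal form.*

Both hypotheses are needed. If a holomorphic field $X\neq0$ is tangent to $M$, the flows of the fields $Z^\gamma X$ give automorphisms tangent to the identity to arbitrarily high order, so (1) fails. Next, Kossovskiy–Shafikov [KS] found nonminimal, holomorphically nondegenerate, real-analytic hypersurfaces which are formally but not biholomorphically equivalent. After a polynomial change of coordinates, two such hypersurfaces agree to any given order. They then have the same normal forms, so (1) and (2) cannot both hold.

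When there is a good homogeneous model, one space $\mathcal N$ serves all of its perturbations. By a *model* $\bar w=\Theta^0$ we mean one of the following.

**(A)** A minimal, holomorphically nondegenerate generic submanifold, with $\Theta^0_j$ homogeneous of weight $[w_j]\geqslant2$, where $[z]=[\bar z]=1$.

**(B)** A real-analytic hypersurface $\operatorname{Im}w=F(z,\zeta,\bar z,\bar\zeta)$, 2-nondegenerate at $0$, with $F$ homogeneous of degree 2 in $(z,\bar z)$ and $F(z,0,\bar z,0)=|z_1|^2\pm|z_2|^2\pm\cdots$. Here $z,\zeta$ have any dimensions, and $[z]=1$, $[\zeta]=0$, $[w]=2$.

Let $\mathfrak g^p$ be the space of formal vector fields whose $i$-th component has weight $[Z_i]+p$. Let $\mathcal R^p$ be the space of series $R=(R_1,\dots,R_d)$ with $R_j$ of weight $[w_j]+p$. Let $\mathfrak a^p\subset\mathfrak g^p$ consist of the infinitesimal automorphisms of the model, and fix real linear projections $\operatorname{pr}\colon\mathfrak g^p\to\mathfrak a^p$. A *perturbation* is a formal generic submanifold with $\Theta\in\Theta^0+\prod_{p\geqslant1}\mathcal R^p$.

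**Theorem 1.2.** *For every model, there is a real vector space $\mathcal N=\prod_{p\geqslant1}\mathcal N^p$, with $\mathcal N^p\subset\mathcal R^p$, such that for every perturbation $M$:*

1. *Given $A^p\in\mathfrak a^p$ for $p\geqslant1$, exactly one map $\operatorname{id}+\sum_{p\geqslant1}X^p$, with $X^p\in\mathfrak g^p$ and $\operatorname{pr}X^p=A^p$, gives $M$ an equation in $\Theta^0+\mathcal N$.*
2. *If $M$ is real-analytic, every formal change of coordinates which gives it such an equation converges.*

Case (A) contains all finite type hypersurfaces of $\mathbb C^2$, and all Levi nondegenerate submanifolds in the sense of [LS]. Case (B) contains all everywhere 2-nondegenerate real-analytic hypersurfaces of constant Levi rank, since these are perturbations of such models by [GKS, Theorem 1.1].

For the model (1.1), write the components of a vector field as $(f,g,h)$. By [FMT], the numbers $f_w(0)$ and $\operatorname{Re}h_{ww}(0)$ are coordinates on $\bigoplus_{p\geqslant1}\mathfrak a^p$. So in $\mathbb C^3$, Theorem 1.2 leaves exactly the same freedom as the main theorem of [FMT], with a different normal space.

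Lastly, a hypersurface of $\mathbb C^{n+1}$ is *finitely nondegenerate* at $0$ if there are multi-indices $\beta_0,\dots,\beta_n$, of length at most $k$ say, such that:
$$
\det\big(\partial_{\bar z}^{\beta_j}\partial_{Z_i}\Theta(0)\big)_{j,i}\neq0.\tag{1.2}
$$
We will see that there are then coordinates, a monomial $\mu(z,\bar z)$ involving $\bar z$ (with a nonzero coefficient), and new positive integer weights, such that:
$$
\Theta=w-\mu+O(m+1),\qquad[w]=[\mu]=m\geqslant[z_i],\qquad[\bar z_i]>[z_i].\tag{1.3}
$$

**Theorem 1.3.** *Let a real-analytic hypersurface satisfy (1.2) and (1.3), and let $\nu\geqslant(2m+5)(m+km+k)$. There is exactly one formal change of coordinates $\operatorname{id}+O(\nu)$ after which none of the series:*
$$
\big(\partial_{\bar z}^{\beta_j}\Theta\big)\big(z,\mu(z,\bar z),\bar z\big)\qquad(0\leqslant j\leqslant n)
$$
*contains a monomial $z^\alpha\mu^e$ of weight $\geqslant\nu$. This change of coordinates converges.*

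For instance, in the class $\mathfrak C_{2,1}$, one takes $\mu=2iz\bar z$. With $\Theta=\sum\Theta_{a,b,c,d,e}\,z^a\zeta^b\bar z^c\bar\zeta^dw^e$, the conditions read:
$$
\sum_{p=0}^e\binom{c+p}{p}(2i)^{-p}\,\Theta_{a+p,\,b,\,c+p,\,0,\,e-p}=0\qquad(c=0,1,2;\ \ 3a+3b+7e\geqslant\nu).
$$
The normal space of Theorem 1.2 is obtained from these by setting finitely many further real coefficients to zero.

Our normal spaces depend on choices, and are not attached to a transverse curve. This is why the necessary condition of [KZ2] does not apply to them. We make no claim about the convergence of the particular normal forms of [Eb] or [LS]. Also, the reality of $\Theta$ is a nonlinear constraint, and we leave open whether Theorem 1.1 holds with linear conditions on the *real* graphing function.

Several ingredients come from earlier work. Reflection identities iterated along Segre sets are due to Baouendi–Ebenfelt–Rothschild [BER1, BER2]. Under our hypotheses, this method is known to give convergence of formal equivalences between *two analytic* submanifolds [Mi, Me, BMR], and jet parametrization of automorphisms [JL]. In a normal form problem, one of the two submanifolds is unknown and a priori formal. Complex graphing functions are normalized in [KZ2], orthogonality conditions are used in [LS], and the weight $[\zeta]=0$ is used in [KK, FMT].

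## 2. Complex Graphs and Segre Maps

We write $\chi$ for $\bar z$, viewed as an independent variable. For a series $\varphi$, we denote by $\bar\varphi$ the series with conjugated coefficients. We always take $T_0^cM=\{w=0\}$. Thus $\Theta(Z,\chi)$ has no constant term, and its linear part is an invertible function of $w$ alone. Any such formal series will be called a *graphing function*. It defines a formal real submanifold when:
$$
\bar\Theta\big(\chi,\Theta(z,w,\chi),z\big)=w.\tag{2.1}
$$
Sections 4 to 7 do not use (2.1).

Changes of coordinates $H=(H^z,H^w)$ fix $0$ and satisfy $\partial_zH^w(0)=0$. Substituting $H(Z)$ for $Z$ turns $\Theta$ into $\Theta'=:H^*\Theta$, the unique solution without constant term of the *fundamental identity*:
$$
\bar H^w(\chi,\Theta')=\Theta\big(H(Z),\bar H^z(\chi,\Theta')\big).\tag{2.2}
$$
One has $(H\circ K)^*=K^*H^*$. For a vector field $X=(f,g)$, put $\Theta_X:=(\operatorname{id}+X)^*\Theta$. The linear part of $X\mapsto\Theta_X-\Theta$ is:
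$$
\mathcal L_\Theta X:=\Theta_Z\,X(Z)+\Theta_\chi\,\bar f(\chi,\Theta)-\bar g(\chi,\Theta).\tag{2.3}
$$

The *Segre maps* of $M$ are defined, with $t_j\in\mathbb C^n$, by:
$$
v^0:=0,\qquad v^{j+1}(t_0,\dots,t_j):=\Big(t_0,\ \bar\Theta\big(\overline{v^j}(t_1,\dots,t_j),t_0\big)\Big).\tag{2.4}
$$
We use two classical theorems on real-analytic generic submanifolds.

* **Bloom–Graham coordinates** ([BG], [BER1, Chapter IV]). If $M$ is minimal at $0$, there are holomorphic coordinates and weights $[z]=[\chi]=1$, $[w_j]\geqslant2$, such that $\Theta_j=\Theta_j^0+O([w_j]+1)$. Here $\Theta^0_j$ is homogeneous of weight $[w_j]$ with linear part $w_j$, and $\bar w=\Theta^0$ is a minimal generic submanifold.
* **Minimality criterion** ([BER2, Theorem 1.1]). $M$ is minimal at $0$ if and only if $v^{d+1}$ has generic rank $N$.

## 3. Road Map

In (2.2), the unknown $\bar H$ is composed with the unknown $\Theta'$. Such a composition normally loses a derivative. But nothing is lost at points $(Z,\chi)$ for which $(\chi,\Theta')$ lies well inside the domain of $\bar H$, even when $Z$ is on the boundary of the domain of $H$. We will impose conditions only at such points.

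Sections 4 to 7 show that convergence then follows from a formal property of $\mathcal L_\Theta$. Sections 8 and 9 construct enough such points to control $H$. Sections 10 to 12 add the finitely many conditions which reduce the ambiguity to an isotropy group.

## 4. Two Norms

Fix positive integer weights $m_1,\dots,m_N$ for $Z$. Put $m:=\max m_i$ and $[\gamma]:=\sum m_i\gamma_i$. Fix also a *frame*, which consists of:

* variables $t$ with positive integer weights;
* a torus $\mathbb T$ in $t$-space, product of circles centered at $0$;
* a polynomial map $v(t)\in\mathbb C^N$, with $v_i$ homogeneous of weight $m_i$, which has rank $N$ at every point of $\mathbb T$.

Add variables $\eta=(\eta',\eta'')\in\mathbb C^N\times\mathbb C^n$ of weight $m+1$, running over unit circles. Let $e$ be the number of variables $(t,\eta)$, and let $\mathcal A:=\mathbb C[[t,\eta]]$. Denote by $|\cdot|$ the $L^2$ norm for the Haar probability measure of the resulting torus. Distinct monomials are orthogonal.

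Let $0<r<1$. For $\varphi=\sum\varphi_k\in\mathcal A$, with $\varphi_k$ of weight $k$, we define an *analytic norm* and a *formal norm*:
$$
\|\varphi\|:=\sum_k(2k+2)^e\,|\varphi_k|\,r^k,\qquad\text{respectively}\qquad\|\varphi\|:=r^{\operatorname{ord}\varphi}.
$$
Here $\operatorname{ord}$ is the weighted order. Both norms are complete and invariant under conjugation. Both are submultiplicative. Indeed, Cauchy–Schwarz gives $\sup|\varphi_k|\leqslant(k+1)^e|\varphi_k|$ on the torus, so for $k\leqslant l$:
$$
(2k+2l+2)^e|\varphi_k\psi_l|\leqslant(2k+2)^e|\varphi_k|\cdot(2l+2)^e|\psi_l|.
$$
A convergent series of order $\geqslant k$ has analytic norm $\leqslant Cr^k$ for small $r$. The norm of a vector is the sum of the norms of its components in the analytic case, and their maximum in the formal case.

For a series $u(Z)$, put $\|u\|:=\|u\circ v\|$. Since $v$ is homogeneous and dominant, $u$ and $u\circ v$ have the same order.

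**Lemma 4.1.** *There is $C$ such that $|(\partial_iu)\circ v|\leqslant Ck\,|u\circ v|$ for all $k$ and all $u$ homogeneous of weight $k$. A series $u(Z)$ converges if and only if its analytic norm is finite for some $r$.*

*Proof.* As $v$ has rank $N$ on the compact set $\mathbb T$, the chain rule bounds $(\partial_iu)\circ v$ pointwise on $\mathbb T$ by a constant times the gradient of $u\circ v$. By orthogonality of monomials, this gradient has $L^2$ norm $\leqslant Ck|u\circ v|$.

By iteration, the coefficient of $Z^\gamma$ in $u$ is at most $\frac{(Ck)^{|\gamma|}}{\gamma!}|u\circ v|\leqslant\exp(NCk)\,|u\circ v|$. So a series of finite norm converges. The converse is clear. ∎

For vector fields, fix one of two conventions: all $a_i:=0$, or all $a_i:=m_i$. Give $Z^\gamma\partial_{Z_i}$ the weight $[\gamma]-a_i$, and let $\|X\|$ be the norm of the vector $(X_i)$ with the $i$-th norm multiplied by $r^{-a_i}$. Let $\mathcal X_\nu$ be the space of formal vector fields of order $\geqslant\nu$.

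**Convention.** All estimates below hold for both norms. When the analytic norm is used, the fixed data are assumed convergent. The number $r$ is small, and constants $C$ do not depend on it.

## 5. Composition with Inner Maps

**Definition 5.1.** A vector $Y\in\mathcal A^N$ is *inner* if:
$$
Y_i=v_i(\sigma t)+h_i,\qquad\operatorname{ord}h_i>m_i,
$$
where $\sigma$ is a weight-preserving linear map such that $|p\circ\sigma|\leqslant2^{-k}|p|$ for all polynomials $p(t)$ homogeneous of weight $k$. It is *deep* if this holds with $\sigma=0$.

**Lemma 5.2.** *Fix $C_1$. For small $r$, for every inner $Y$ with $\|h_i\|\leqslant C_1r^{m_i+1}$, and for every series $u(Z)$:*
$$
\|u(Y)\|\leqslant\|u\|,\qquad\|(\partial_iu)(Y)\|\leqslant Cr^{-m}\|u\|.
$$

*Proof.* For the formal norm, this is clear. For the analytic norm, it suffices to treat $u$ homogeneous of weight $k$. Expand:
$$
u(Y)=\sum_\gamma\frac1{\gamma!}\,(\partial^\gamma u)\big(v(\sigma t)\big)\,h^\gamma.
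$$
By Lemma 4.1, the term of index $\gamma$ has norm at most:
$$
\frac1{\gamma!}\,2^{-k+[\gamma]}\,(Ck)^{|\gamma|}\,r^{-[\gamma]}\|u\|\cdot C_1^{|\gamma|}r^{[\gamma]+|\gamma|}\ \leqslant\ 2^{-k}\,\frac{(C'kr)^{|\gamma|}}{\gamma!}\,\|u\|.
$$
Hence $\|u(Y)\|\leqslant2^{-k}\exp(NC'kr)\|u\|\leqslant(2/3)^k\|u\|$, for $r$ small independently of $k$. Applying this to $\partial_iu$ gives the bound $(2/3)^{k-m_i}\,Ck\,r^{-m_i}\|u\|$, and $k(2/3)^k$ is bounded. ∎

## 6. Normalization Operators

A *test point* is a pair of polynomial maps $(U(t),c(t))\in\mathbb C^N\times\mathbb C^n$ vanishing at $0$, such that either $U=v$ or $U$ is inner.

For $R\in\mathbb C[[Z,\chi]]^d$, let $ER\in\mathbb C[[t]]^N$ be a fixed finite sum of terms:
$$
p(t)\,(\partial^\gamma R_j)(U,c)\qquad\text{or}\qquad p(t)\,\overline{(\partial^\gamma R_j)(U,c)}.\tag{6.1}
$$
Here $p\in\mathbb C[t]^N$, the pair $(U,c)$ is a test point, and $|\gamma|\leqslant q$. We require that *$\partial^\gamma$ involves only $\chi$ when $U=v$.*

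Let $\Delta_0(t)$ be an $N\times N$ matrix of homogeneous polynomials of weight $\omega$, invertible on $\mathbb T$. For $\varphi\in\mathbb C[[t]]^N$, define a vector field $\Pi\varphi:=\sum_kX_{(k)}$ as follows. The components of $X_{(k)}$ are homogeneous of weight $k$, and $\Delta_0\,(X_{(k)}\circ v)$ is the orthogonal projection of $\varphi_{k+\omega}$ onto the space of all vectors of this form. Then:
$$
\Pi\big(\Delta_0\,(X\circ v)\big)=X,\qquad\|\Pi\varphi\|\leqslant Cr^{-\omega-m}\|\varphi\|.
$$
The bound holds because $\Delta_0^{-1}$ is bounded on $\mathbb T$.

We call $T:=\Pi E$ a *normalization operator*. It is real linear. We write $T_\nu R$ for the part of $TR$ of weight $\geqslant\nu$, and we put:
$$
b:=\omega+m+q(m+1),\qquad\nu_0:=(2m+5)\,b.
$$
For each test point, let $R^\sharp:=R(U+\eta',c+\eta'')$, where $\eta'$ is replaced by $0$ when $U=v$. The derivatives in (6.1) are multiples of coefficients of $R^\sharp$ with respect to $\eta$. Therefore:
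$$
\|TR\|\leqslant Cr^{-b}\max\|R^\sharp\|,\qquad\operatorname{ord}TR\geqslant\min\operatorname{ord}R^\sharp-b,\tag{6.2}
$$
where the maximum and minimum are over the test points of $E$. In particular, $T$ preserves convergence.

**Definition 6.1.** A graphing function $\Theta$ is *regular* for $T$ if:

* **(R1)** for each test point of $E$, the conjugate of $\big(c,\Theta(U,c)\big)$ is inner;
* **(R2)** $\operatorname{ord}(T\mathcal L_\Theta W-W)>\operatorname{ord}W$ for all nonzero $W\in\mathcal X_{\nu_0}$.

**Lemma 6.2.** *If $\Theta$ is regular and $\Theta'-\Theta$ has no term of ordinary degree $\leqslant2b$, then $\Theta'$ is regular.*

*Proof.* The series $(\Theta'-\Theta)^\sharp$ has order $\geqslant2b+1>m$, which gives (R1). By (2.3), the order of $(\mathcal L_{\Theta'}W-\mathcal L_\Theta W)^\sharp$ is at least $\operatorname{ord}W+2b+1-m$. Since $b\geqslant m$, (6.2) gives (R2). ∎

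**Observation 6.3.** *Let $Y(t)$ be deep, $|\gamma|\leqslant q$, $p\in\mathbb C[[t]]^N$ and $0\neq W\in\mathcal X_{\nu_0}$. Then $\Pi\big(p\,(\partial^\gamma W_i)(Y)\big)$ has order $>\operatorname{ord}W$. The same holds with $\bar W_i$ in place of $W_i$.*

*Proof.* A monomial of weight $k$ has at least $k/m$ factors, and each factor gains a unit of order when $Y$ is substituted. So the order in question is at least:
$$
\big(1+\tfrac1m\big)(\operatorname{ord}W-qm)-\omega-m=\operatorname{ord}W+\tfrac1m\operatorname{ord}W-b>\operatorname{ord}W.\qquad∎
$$

## 7. The Convergence Theorem

Put $s:=2b+2$, so that $m+2\leqslant s<\nu_0$.

**Lemma 7.1.** *Assume (R1). At every test point, $\|(\mathcal L_\Theta W)^\sharp\|\leqslant C\|W\|$. Moreover, for $X,X'\in\mathcal X_{\nu_0}$ of norm $\leqslant r^s$:*
$$
\big\|\big(\Theta_X-\Theta_{X'}-\mathcal L_\Theta(X-X')\big)^\sharp\big\|\leqslant Cr^{s-m}\|X-X'\|.
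$$

*Proof.* Write $R^\sharp=R(Y,y)$. Thus $Y=v$, or $Y$ is inner. Let $\mathcal B$ be the set of $\delta\in\mathcal A^d$ with $\operatorname{ord}\delta>m$ and $\|\delta\|\leqslant r^{m+1}$. Put:
$$
\Xi_\delta:=\big(y,\ \Theta(Y,y)+\delta\big).
$$
By (R1), the conjugate of $\Xi_\delta$ is inner, with a constant $C_1$ independent of $\delta\in\mathcal B$. Lemma 5.2 and integration along the segment from $\delta'$ to $\delta$ give:
$$
\|W(Y)\|\leqslant\|W\|,\qquad\|\bar W(\Xi_\delta)\|\leqslant\|W\|,\qquad\|\bar W(\Xi_\delta)-\bar W(\Xi_{\delta'})\|\leqslant Cr^{-m}\|W\|\,\|\delta-\delta'\|.\tag{7.1}
$$
When $Y=v$, the first inequality holds by definition of the norm.

For $A,B\in\mathcal A^N$ without constant terms, set:
$$
\Psi(A,B):=\Theta(Y+A,\,y+B^z)-\Theta(Y,y)-B^w.
$$
Its linear part $\Psi_1$ has norm $\leqslant C$. On arguments of norm $\leqslant r^s$, the map $\Psi-\Psi_1$ is $Cr^s$-Lipschitz. By (2.3):
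$$
(\mathcal L_\Theta W)^\sharp=\Psi_1\big(W(Y),\bar W(\Xi_0)\big),
$$
which proves the first claim.

By (2.2), the series $\delta:=(\Theta_X-\Theta)^\sharp$ is the only solution without constant term of:
$$
\delta=\Psi\big(X(Y),\bar X(\Xi_\delta)\big).\tag{7.2}
$$
On $\mathcal B$, the right-hand side has order $>m$, has norm $\leqslant C\|X\|\leqslant r^{m+1}$, and is $Cr^{s-m}$-Lipschitz in $\delta$. So it is a contraction of $\mathcal B$. Hence $\delta\in\mathcal B$ and $\|\delta\|\leqslant Cr^s$.

Let $\delta'$ correspond to $X'$, and let $W:=X-X'$. Subtracting the two equations (7.2) gives $\|\delta-\delta'\|\leqslant C\|W\|$. Now:
$$
\bar X(\Xi_\delta)-\bar X'(\Xi_{\delta'})-\bar W(\Xi_0)=\big[\bar W(\Xi_\delta)-\bar W(\Xi_0)\big]+\big[\bar X'(\Xi_\delta)-\bar X'(\Xi_{\delta'})\big].
$$
By (7.1), both brackets have norm $\leqslant Cr^{s-m}\|W\|$. With the bounds on $\Psi_1$ and $\Psi-\Psi_1$, we get $\|\delta-\delta'-(\mathcal L_\Theta W)^\sharp\|\leqslant Cr^{s-m}\|W\|$. ∎

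**Theorem 7.2.** *Let $\Theta$ be regular for $T$, and let $\nu\geqslant\nu_0$. Then $X\mapsto T_\nu\Theta_X$ is a bijection of $\mathcal X_\nu$, and:*
$$
\operatorname{ord}(T_\nu\Theta_X-T_\nu\Theta_{X'})=\operatorname{ord}(X-X').\tag{7.3}
$$
*If $\Theta$ and $T_\nu\Theta_X$ converge, then $X$ converges.*

*Proof.* Let $K:=T\mathcal L_\Theta-\operatorname{id}$ on $\mathcal X_\nu$. We claim that $\|KW\|\leqslant Cr\|W\|$. For the formal norm, this is (R2). For the analytic norm, $K$ is bounded at one small radius $r_0$, by (6.2) and Lemma 7.1. If $W$ has weight $p$ and $r\leqslant r_0$, then (R2) gives:
$$
\|KW\|_r\leqslant(r/r_0)^{p+1}\|KW\|_{r_0}\leqslant C\,(r/r_0)\,\|W\|_r.
$$
Summing over $p$ proves the claim.

Given $V\in\mathcal X_\nu$, put $\Phi(X):=X-T_\nu\Theta_X+V$. With $W=X-X'$:
$$
\Phi(X)-\Phi(X')=-KW-T_\nu\big(\Theta_X-\Theta_{X'}-\mathcal L_\Theta W\big).
$$
On the ball $\|X\|\leqslant r^s$ of $\mathcal X_\nu$, this has norm at most $C(r+r^{s-m-b})\|W\|\leqslant\frac12\|W\|$. Also $\|\Phi(0)\|\leqslant Cr^\nu\leqslant\frac12r^s$. So $\Phi$ has a unique fixed point in the ball.

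For the formal norm, the ball is all of $\mathcal X_\nu$. This gives the bijection. It also gives (7.3), since $\Phi$ strictly raises the order of differences. If $\Theta$ and $V$ converge, the analytic norm provides a convergent fixed point, which must be the formal one. ∎

**Corollary 7.3.** *Let $\Theta$ converge, let $H$ be a formal change of coordinates, and let $\Theta':=H^*\Theta$. If $\Theta'$ is regular for $T$, and $T_\nu\Theta'$ converges for some $\nu\geqslant\nu_0$, then $H$ converges.*

*Proof.* Let $\Lambda$ be a Taylor polynomial of $H$ of high degree. Then $H=\Lambda\circ(\operatorname{id}+X)$ with $X\in\mathcal X_\nu$. The series $\Lambda^*\Theta$ converges, and it is regular by Lemma 6.2. Since $(\Lambda^*\Theta)_X=\Theta'$, Theorem 7.2 applies. ∎

## 8. Finitely Nondegenerate Hypersurfaces

We first justify (1.3). A finitely nondegenerate hypersurface is minimal [BER1]. In Bloom–Graham coordinates, after removing pluriharmonic terms, $\Theta^0=w+\theta(z,\chi)$. Here $\theta\neq0$ is homogeneous of some degree $l\geqslant2$, and all its monomials involve $\chi$.

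Choose positive integer weights $[z_i]<[\chi_i]$ for which the monomials of $\theta$ have distinct weights. Let $-\mu$ be the lightest term of $\theta$. Add the same large integer to all these weights, and put $[w]:=[\mu]$. All monomials in $(z,\chi)$ of degree $>l$ are then heavier than $\mu$, and (1.3) follows.

*Proof of Theorem 1.3.* Take $t:=(z,\chi)$, the unit torus, and $v:=(z,\mu)$. Since the monomial $\mu$ involves $\chi$, this is a frame. Take $a_i=0$ and the single test point $(v,\chi)$. Put:
$$
ER:=\Big(\big(\partial_\chi^{\beta_j}R\big)(v,\chi)\Big)_{0\leqslant j\leqslant n},\qquad A:=\big(\partial_\chi^{\beta_j}\partial_{Z_i}\Theta\big)_{j,i},\qquad\Delta_0:=A(0).
$$
Thus $\omega=0$, $q=k$ and $\nu_0=(2m+5)(m+km+k)$.

By (1.3), the vector $Y:=(\chi,\Theta(v,\chi))$ is deep, which gives (R1). By (2.3), $E\mathcal L_\Theta W$ is the sum of $A(v,\chi)\,(W\circ v)$ and of terms $p\,(\partial^\gamma\bar W_i)(Y)$ with $|\gamma|\leqslant k$. As $A(v,\chi)-\Delta_0$ has positive order, Observation 6.3 gives (R2).

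The matrix $\Delta_0$ is constant and invertible. So the orthogonal projection defining $\Pi$ just retains the monomials $z^\alpha\mu^e$ in each component. Hence the conditions of the theorem say that $T_\nu\Theta_X=0$. Theorem 7.2 concludes. ∎

The proof of regularity applies to every formal $\Theta$ satisfying (1.2) and (1.3). Note also that $\ker T_\nu$ depends only on $\mu$, $\nu$, the weights and the $\beta_j$.

## 9. Reflection Along Segre Chains

Now let $M$ be as in Theorem 1.1, with the Bloom–Graham weights $m_i$. Put $\ell:=d+1$. Let $v(t_0,\dots,t_d)$ be the Segre map $v^\ell$ of the *homogeneous part* $\bar w=\Theta^0$. Give all the variables $t$ the weight 1. Then $v_i$ is homogeneous of weight $m_i$, and $v$ has generic rank $N$.

Put $t_\ell:=0$ and $\sigma t:=(t_1,\dots,t_d,0)$. By (2.4), $v(\sigma t)=v^d(t_1,\dots,t_d)$. So the conjugate of (2.1) gives:
$$
\big(t_1,\ \Theta^0(v(t),t_1)\big)=\bar v(\sigma t).\tag{9.1}
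$$

Write $\varphi^{(j)}:=\varphi$ for even $j$, and $\varphi^{(j)}:=\bar\varphi$ for odd $j$. With new variables $y=(y_1,\dots,y_\ell)$, where $y_j\in\mathbb C^n$, define the Segre chain issued from $Z$:
$$
S_0:=Z,\qquad S_j:=\big(y_j,\ \Theta^{(j-1)}(S_{j-1},y_j)\big).
$$
For a series $\varphi(Z,y)$, let $\varphi^\flat(t)$ be its value at $Z=v(t)$, $y_j=t_j$. By (9.1) and induction, componentwise:
$$
(S_j^\flat)^{(j)}=v(\sigma^jt)+\text{terms of higher weight}.\tag{9.2}
$$

**Lemma 9.1.** *There are a convergent series $\Delta(Z,y)$ with $\Delta^\flat\not\equiv0$, and matrices $\mathcal P_1,\dots,\mathcal P_\ell,\mathcal Q$ of linear differential operators in $y$ with coefficients in $\mathbb C\{Z,y\}$, such that for every formal vector field $X$:*
$$
\Delta\,X(Z)=\sum_{j=1}^\ell\mathcal P_j\Big[(\mathcal L_\Theta X)^{(j-1)}(S_{j-1},y_j)\Big]+\mathcal Q\big[X^{(\ell)}(S_\ell)\big].\tag{9.3}
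$$

*Proof.* The rows $\partial_\chi^\beta\partial_Z\Theta_j(Z,0)$ have rank $N$ over the fraction field of $\mathbb C\{Z\}$. Otherwise, a nonzero convergent vector $a(Z)$ would satisfy $\Theta_Z\,a\equiv0$, and $\sum a_i\partial_{Z_i}$ would be tangent to $M$.

Choose $N$ pairs $(\beta,j)$ for which the determinant $D(Z,\chi)$ of the rows $\partial_\chi^\beta\partial_Z\Theta_j(Z,\chi)$ is nonzero. Apply the corresponding derivatives to (2.3). Cramer's rule gives:
$$
D\,X(Z)=\mathcal K\big[\mathcal L_\Theta X\big]+\mathcal K'\big[\bar X(\chi,\Theta)\big],\tag{9.4}
$$
where $\mathcal K,\mathcal K'$ are differential operators in $\chi$ alone.

We prove an identity of the shape (9.3), with $\Delta\not\equiv0$, by induction on the length of the chain. For length 0, take $\Delta=1$ and $\mathcal Q=\operatorname{id}$. Suppose it holds for length $j-1$, with $\mathcal Q$ of order $\leqslant h$. The map $(Z,y)\mapsto(S_{j-1},y_j)$ is a submersion at $0$, so $D_j:=D^{(j-1)}(S_{j-1},y_j)$ is nonzero. Since $S_{j-1}$ does not depend on $y_j$, identity (9.4), conjugated when $j$ is even, gives:
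$$
D_j\,X^{(j-1)}(S_{j-1})=\mathcal K_j\Big[(\mathcal L_\Theta X)^{(j-1)}(S_{j-1},y_j)\Big]+\mathcal K_j'\big[X^{(j)}(S_j)\big],
$$
with differential operators $\mathcal K_j,\mathcal K_j'$ in $y_j$. By Leibniz's rule, $D_j^{h+1}\,\mathcal Q\circ D_j^{-1}$ has no denominators. Multiplying the identity of length $j-1$ by $D_j^{h+1}$ and substituting yields the identity of length $j$.

Lastly, $(\partial_y^\gamma\Delta)^\flat\not\equiv0$ for some $\gamma$. Otherwise, Taylor's formula would give $\Delta(v(t),y)\equiv0$, which is impossible since $v$ is dominant. Apply $\partial_y^\gamma$ to the identity. As $X(Z)$ does not depend on $y$, this replaces $\Delta$ by $\partial_y^\gamma\Delta$. ∎

**Proposition 9.2.** *With either convention for the $a_i$, there is a normalization operator $T$, built from a Taylor polynomial of $\Theta$, for which $\Theta$ is regular. If $\Theta=\Theta^0$, then $T(\mathcal R^p)\subset\mathfrak g^p$ for all $p$.*

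*Proof.* Let $q$ bound the orders of the operators in (9.3). Let $\Delta_0$ be the lowest nonzero homogeneous part of $\Delta^\flat$, of weight $\omega$. We view it as a scalar matrix. This fixes $b$ and $\nu_0$.

*The torus.* Let $J$ be a nonzero $N\times N$ minor of $dv$. Take an integer $K\geqslant2$ larger than the degree of $J\Delta_0$. List the scalar coordinates of $t_0$, then those of $t_1$, and so on, and give the $a$-th one the radius $\varepsilon^{K^a}$. Distinct monomials of $J\Delta_0$ then have moduli which are distinct powers of $\varepsilon$. For small $\varepsilon$, one term dominates, so $J\Delta_0$ has no zero on $\mathbb T$. Moreover, the radii of $t_{j+1}$ are at most half those of $t_j$. Hence $\sigma,\dots,\sigma^\ell=0$ satisfy the inequality of Definition 5.1.

*Truncation.* The coefficients in (9.3) were obtained from $\Theta$ by a fixed finite sequence of sums, products, derivatives, conjugations and substitutions. Perform the same operations on a Taylor polynomial $P$ of $\Theta$. We obtain (9.3) for $P$, with polynomial coefficients and the same $q$. Truncate at a degree $\geqslant2b$ so large that $\Delta_0$ is unchanged. Then (9.2) still holds. From now on, $S_j,\Delta,\mathcal P_j,\mathcal Q$ refer to $P$.

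*The operator.* Put:
$$
ER:=\sum_{j=1}^\ell\Big(\mathcal P_j\big[R^{(j-1)}(S_{j-1},y_j)\big]\Big)^\flat,\qquad T:=\Pi E.
$$
By the chain rule, $E$ has the form (6.1), with test points $\big((S_{j-1}^\flat)^{(j-1)},\,t_j\big)$. For $j=1$, we have $U=v$, and only $\chi$-derivatives occur because $S_0=Z$ does not depend on $y$. For $j\geqslant2$, the map $U$ is inner by (9.2).

*Regularity.* At the $j$-th test point, the conjugate of $(c,P(U,c))$ is $(S_j^\flat)^{(j)}$, which is inner. So $P$ satisfies (R1). By (9.3):
$$
T\mathcal L_PW-W=\Pi\big((\Delta^\flat-\Delta_0)\,(W\circ v)\big)-\Pi\Big(\mathcal Q\big[W^{(\ell)}(S_\ell)\big]^\flat\Big).
$$
As $\Delta_0$ is scalar, $\Pi$ acts componentwise, so the first term has order $>\operatorname{ord}W$. The second one does too, by Observation 6.3, because $S_\ell^\flat$ is deep. Thus $P$ is regular. By Lemma 6.2, so is $\Theta$.

If $\Theta=\Theta^0$, then $P=\Theta^0$. Identity (2.3) is then weighted homogeneous, and every step of the proof of Lemma 9.1 preserves homogeneity. So for $R\in\mathcal R^p$, the $i$-th component of $ER$ has weight $\omega+m_i+p$. This means that $TR\in\mathfrak g^p$. ∎

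## 10. Perturbations of Homogeneous Models

Let $\Theta^0$ be a model, and put $\mathcal L_0:=\mathcal L_{\Theta^0}$. This operator maps $\mathfrak g^p$ to $\mathcal R^p$, with kernel $\mathfrak a^p$.

**Assertion 10.1.** *There are a normalization operator $T$ and an integer $\nu\geqslant\nu_0$ such that:*

1. *$\Theta^0$ is regular for $T$, and $T_\nu(\mathcal R^p)\subset\mathfrak g^p$ for all $p\in\mathbb Z$;*
2. *every $\Theta\in\Theta^0+\prod_{p\geqslant1}\mathcal R^p$ is regular for an operator $T'$ with the same $\nu_0$ and with $\ker T'_\nu=\ker T_\nu$.*

*Proof.* In case (A), take $T'=T$ from Proposition 9.2, with $a_i=m_i$. Terms of higher weight do not affect (R1). Moreover, $\mathcal L_\Theta-\mathcal L_0$ maps $\mathfrak g^p$ into $\prod_{p'>p}\mathcal R^{p'}$. As $T$ respects the grading, (R2) holds for $\Theta$.

In case (B), use auxiliary weights: 3 for all the $z_j$ and $\zeta_j$, 4 for $\bar z_1$, 5 for the other conjugate variables, and 7 for $w$. Every $\Theta$ under consideration satisfies (1.3) with $\mu=2iz_1\bar z_1$.

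Choose the $\beta_j$ so that (1.2) holds for $\Theta^0$, and return to the weights of the model. The entry $(j,i)$ of the matrix (1.2) of $\Theta^0$ vanishes unless $[\beta_j]+[Z_i]=2$. Hence $\sum[\beta_j]+\sum[Z_i]=2N$. For $\Theta$, this entry vanishes when $[\beta_j]+[Z_i]<2$, and is unchanged when $[\beta_j]+[Z_i]=2$. So the two determinants are equal.

Section 8 now provides $T$ and $T'$, with the same kernel. The substitution $w=\mu$, the selection of monomials and the matrix $\Delta_0$ of $\Theta^0$ all respect the grading of the model. This gives (1). ∎

*Proof of Theorem 1.2.* By (R2), $T_\nu\mathcal L_0$ is a bijection of $\mathcal X_\nu$, and it respects the grading of the model. With $\mathcal K^p:=\mathcal R^p\cap\ker T_\nu$, it follows that:
$$
\mathcal R^p=\mathcal L_0(\mathfrak g^p\cap\mathcal X_\nu)\oplus\mathcal K^p.
$$
Only finitely many monomial vector fields lie outside $\mathcal X_\nu$. So $\bigoplus_{p\geqslant1}(\mathcal K^p\cap\mathcal L_0\mathfrak g^p)$ has finite dimension. Choose real or imaginary parts of Taylor coefficients which form coordinates on this space. Let $\mathcal N^p\subset\mathcal K^p$ be the subspace on which they vanish. Then:
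$$
\mathcal R^p=\mathcal L_0\mathfrak g^p\oplus\mathcal N^p\qquad(p\geqslant1).
$$

We now run Moser's induction [CM]. For $X=\sum_{p\geqslant1}X^p$, the $\mathcal R^p$-component of $\Theta_X$ equals $\mathcal L_0X^p$ plus terms depending only on $\Theta$ and $X^1,\dots,X^{p-1}$. Exactly one $X^p$ with $\operatorname{pr}X^p=A^p$ puts this component in $\mathcal N^p$. This proves (1).

Suppose $\Theta$ converges and $\Theta'=H^*\Theta\in\Theta^0+\mathcal N$. Then $\Theta'$ is regular for an operator $T'$ as in Assertion 10.1, and $T'_\nu\Theta'=T'_\nu\Theta^0$ converges. Corollary 7.3 proves (2). ∎

## 11. Existence and Convergence in the General Case

We turn to Theorem 1.1. Take $T$ from Proposition 9.2, with $a_i=0$. Put $\kappa:=\nu_0$, and let $L\geqslant2\kappa$ be so large that $\Theta^{\leqslant L}$ contains the polynomial $P$. By Lemma 6.2, every series $\Theta'=\Theta^{\leqslant L}+O(L+1)$ is regular. By (6.2):
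$$
\operatorname{ord}TR\geqslant\operatorname{ord}R-b.\tag{11.1}
$$

Write $\mathcal L:=\mathcal L_{\Theta^{\leqslant L}}$. This operator does not lower orders. By (R2), $T_\kappa\mathcal L$ is an order-preserving linear bijection of $\mathcal X_\kappa$. Put:
$$
\mathfrak k:=\{X\in\mathcal X_\kappa:\ \mathcal LX=O(L+1)\},\qquad\mathfrak h:=T_\kappa\mathcal L(\mathfrak k).
$$
Both spaces contain $\mathcal X_{L+1}$. By (11.1), both lie in $\mathcal X_{L+1-b}$. Choose a real linear projection $\pi\colon\mathcal X_\kappa\to\mathfrak h$ which preserves the space of polynomial fields of weight $\leqslant L$. It changes only finitely many coefficients. Define the normal space:
$$
\mathcal N:=\{R=O(L+1):\ \pi T_\kappa R=0\}.
$$

**Proposition 11.1.** *For every $\Theta'=\Theta^{\leqslant L}+O(L+1)$, exactly one $X\in\mathcal X_\kappa$ satisfies $\Theta'_X\in\Theta^{\leqslant L}+\mathcal N$. If $\Theta'$ converges, so does $X$.*

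*Proof.* By Theorem 7.2, the map $G(X):=T_\kappa(\Theta'_X-\Theta')$ is an order-preserving bijection of $\mathcal X_\kappa$. We claim that:
$$
\Theta'_X-\Theta'=O(L+1)\quad\Longleftrightarrow\quad G(X)\in\mathfrak h.
$$
Each side forces $X\in\mathcal X_{L+1-b}$. For such $X$, expanding (2.2) gives:
$$
\operatorname{ord}\big(\Theta'_X-\Theta'-\mathcal LX\big)\geqslant2(L+1-b)-m\geqslant L+1+b.
$$
So the left side means that $X\in\mathfrak k$. Also $G(X)-T_\kappa\mathcal LX\in\mathcal X_{L+1}\subset\mathfrak h$, so the right side means that $X\in\mathfrak k$ as well. This proves the claim.

Consequently, $\Theta'_X\in\Theta^{\leqslant L}+\mathcal N$ if and only if:
$$
G(X)=-\pi T_\kappa\big(\Theta'-\Theta^{\leqslant L}\big).
$$
By Theorem 7.2, this equation has a unique solution, which converges when $\Theta'$ does. ∎

*Proof of Theorem 1.1 (2).* Write a normalizing map as $H=\Lambda\circ(\operatorname{id}+X)$, where $\Lambda$ is a Taylor polynomial of $H$ of high degree. Then $X\in\mathcal X_\kappa$, and $\Lambda^*\Theta'=\Theta^{\leqslant L}+O(L+1)$ converges. Proposition 11.1, applied to $\Lambda^*\Theta'$, shows that $X$ converges. ∎

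Let $H_0=\operatorname{id}+O(\kappa)$ be the map which normalizes $M$ itself. If $\psi$ is a formal automorphism of $M$, then $\psi\circ H_0$ is normalizing. So $\psi$ converges, as is known from [BMR].

## 12. Uniqueness of the Normal Form

**Lemma 12.1.** *Let $\Theta_1$ and $H^*\Theta_1$ define formal generic submanifolds, both of the form $\Theta^{\leqslant L}+O(L+1)$. Then $H^*\Theta_2=\Theta^{\leqslant L}+O(L+1)$ whenever $\Theta_2=\Theta^{\leqslant L}+O(L+1)$.*

*Proof.* Let $v'$ and $v''$ be the Segre maps of order $\ell$ of $H^*\Theta_1$ and of $\Theta_1$. Both equal $v$ up to terms of higher weight. The conjugate of (2.2) and induction in (2.4) give $H\circ v'=v''\circ\tau$, for a formal map $\tau(t)$ with $\tau(0)=0$. Since $v$ is dominant:
$$
\operatorname{ord}H_i=\operatorname{ord}(H_i\circ v')\geqslant m_i.
$$
Therefore, replacing $\Theta_1$ by $\Theta_2$ changes equation (2.2) only by $O(L+1)$. Its solution also changes by $O(L+1)$. ∎

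**Lemma 12.2.** *For $L$ large, every formal $H$ with $H^*\Theta=\Theta+O(L+1)$ has the form $\psi+O(\kappa)$, with $\psi\in\operatorname{Aut}(M,0)$.*

*Proof.* Let $\mathcal J$ be the set of polynomial changes of coordinates $\Lambda$, with terms of weight $<\kappa$, such that $\Lambda^*\Theta-\Theta$ has no term of ordinary degree $\leqslant2b$. For $\Lambda\in\mathcal J$, Lemma 6.2 and Theorem 7.2 give a unique $X(\Lambda)\in\mathcal X_\kappa$ such that:
$$
\Omega(\Lambda):=(\Lambda^*\Theta)_{X(\Lambda)}-\Theta\qquad\text{satisfies}\qquad T_\kappa\Omega(\Lambda)=0.
$$
The iteration in the proof of Theorem 7.2 gains a unit of order at each step. So each Taylor coefficient of $\Omega(\Lambda)$ is a fixed polynomial in the coefficients of $\Lambda$, in $1/\det\partial_w\Lambda^w(0)$, and in their conjugates. By Hilbert's basis theorem, there is an integer $L_1$, independent of $L$, such that $\Omega(\Lambda)=O(L_1)$ implies $\Omega(\Lambda)=0$.

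Take $L\geqslant L_1+b$, and let $\Lambda$ be the part of $H$ of weight $<\kappa$. Since $\kappa>2bm$, we have $\Lambda\in\mathcal J$. Solve $T_\kappa(H^*\Theta)_{X'}=T_\kappa\Theta$ for $X'\in\mathcal X_\kappa$. By (7.3) and (11.1), $\operatorname{ord}X'\geqslant L+1-b$.

Put $\psi:=H\circ(\operatorname{id}+X')$. Then $\psi=\Lambda+O(\kappa)$, so $\psi=\Lambda\circ(\operatorname{id}+X(\Lambda))$ by uniqueness. Hence:
$$
\Omega(\Lambda)=\psi^*\Theta-\Theta=O(L+1-b).
$$
So $\Omega(\Lambda)=0$, and $\psi$ is an automorphism of $M$. ∎

*Proof of Theorem 1.1 (1) and (3).* Let $\Theta'$ define $M'$, and let $\psi\in\operatorname{Aut}(M,0)$. By Lemma 12.1, $\psi^*\Theta'=\Theta^{\leqslant L}+O(L+1)$. The maps $\psi+O(\kappa)$ are exactly the maps $\psi\circ(\operatorname{id}+X)$ with $X\in\mathcal X_\kappa$. By Proposition 11.1, exactly one of them is normalizing.

Conversely, let $H$ normalize $M'$. Lemma 12.1 gives $H^*\Theta=\Theta+O(L+1)$. By Lemma 12.2, $H=\psi+O(\kappa)$ for some automorphism $\psi$. This $\psi$ is unique, because by (7.3), $\Theta_X=\Theta$ with $X\in\mathcal X_\kappa$ forces $X=0$. This proves (1).

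For $M'=M$, the normalizing maps are therefore the maps $\psi\circ H_0$. They all give the same equation $H_0^*\Theta$. Formally equivalent submanifolds have the same normal forms, and submanifolds sharing a normal form are formally equivalent. This proves (3). ∎

## References

[BER1] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Real submanifolds in complex space and their mappings*, Princeton Math. Series 47, 1999.

[BER2] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Dynamics of the Segre varieties of a real submanifold in complex space*, J. Algebraic Geom. 12 (2003); arXiv:math/0008112.

[BG] T. Bloom, I. Graham, *On "type" conditions for generic real submanifolds of $\mathbb C^n$*, Invent. Math. 40 (1977), 217–243.

[BMR] M. S. Baouendi, N. Mir, L. P. Rothschild, *Reflection ideals and mappings between generic submanifolds in complex space*, J. Geom. Anal. 12 (2002).

[CM] S. S. Chern, J. K. Moser, *Real hypersurfaces in complex manifolds*, Acta Math. 133 (1974), 219–271.

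[Eb] P. Ebenfelt, *Normal forms and biholomorphic equivalence of real hypersurfaces in $\mathbb C^3$*, arXiv:math/9705201.

[FMT] W.-G. Foo, J. Merker, T.-A. Ta, *On convergent Poincaré-Moser reduction for Levi degenerate embedded 5-dimensional CR manifolds*, arXiv:2003.01952.

[GKS] J. Gregorovič, M. Kolář, D. Sykes, *Models of 2-nondegenerate CR hypersurfaces in $\mathbb C^N$*, arXiv:2404.06525.

[JL] R. Juhlin, B. Lamel, *Automorphism groups of minimal real-analytic CR manifolds*, J. Eur. Math. Soc. 15 (2013).

[KK] M. Kolář, I. Kossovskiy, *A complete normal form for everywhere Levi degenerate hypersurfaces in $\mathbb C^3$*, arXiv:1905.05629.

[KKZ] M. Kolář, I. Kossovskiy, D. Zaitsev, *Normal forms in Cauchy-Riemann geometry: a survey*, arXiv:1606.08091.

[Ko1] M. Kolář, *Normal forms for hypersurfaces of finite type in $\mathbb C^2$*, arXiv:math/0609746.

[Ko2] M. Kolář, *Finite type hypersurfaces with divergent normal form*, Math. Ann. 354 (2012).

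[KS] I. Kossovskiy, R. Shafikov, *Divergent CR-equivalences and meromorphic differential equations*, J. Eur. Math. Soc. 18 (2016).

[KZ1] I. Kossovskiy, D. Zaitsev, *Convergent normal form for real hypersurfaces at generic Levi degeneracy*, arXiv:1405.1743.

[KZ2] I. Kossovskiy, D. Zaitsev, *Convergent normal form and canonical connection for hypersurfaces of finite type in $\mathbb C^2$*, arXiv:1409.7506.

[LS] B. Lamel, L. Stolovitch, *Convergence of the Chern-Moser-Beloshapka normal forms*, arXiv:1705.04067.

[Me] J. Merker, *Convergence of formal equivalences of hypersurfaces*, arXiv:math/0012222.

[Mi] N. Mir, *Formal biholomorphic maps of real analytic hypersurfaces*, arXiv:math/0002235.

[OSV] P. J. Olver, M. Sabzevari, F. Valiquette, *Convergence of normal form power series for infinite-dimensional Lie pseudo-group actions*, arXiv:2506.08869.

[Sa] M. Sabzevari, *Holomorphic normal forms of six-dimensional totally nondegenerate CR manifolds in $\mathbb C^5$*, arXiv:2608.00684.
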